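# NON-COMPUTABLE ENTROPY FOR POLYNOMIAL FLOWS AND NAVIER–STOKES TYPE QUADRATIC SYSTEMS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether the topological entropy of an explicitly given smooth dynamical system can be computed to any prescribed accuracy is a question of Milnor. We answer it in the negative for polynomial differential equations with rational coefficients, and we determine all the values that occur. A nonnegative number is the entropy of such an equation on a sphere if and only if it is the infimum of a computable sequence of rationals, and the sphere $S^{17}$ suffices. The same numbers are the entropies of the global attractors of forced and damped quadratic systems with an energy-conserving nonlinearity. In particular, each class contains a single system whose entropy no algorithm can approximate. The constructions rest on auxiliary variables, some of which give a quadratic energy law as in the "Invariant Energy Quadratization" approach.

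**1. Introduction.** Topological entropy is the exponential rate at which a dynamical system produces distinguishable orbits, and it is the standard quantitative measure of chaos. Milnor [21] asked whether it can be computed, at least in principle, for an explicitly given system and a given error tolerance. He recalled that the answer is negative for cellular automata, and he left the question open for smooth systems of higher dimension.

A negative answer can take two forms. The weaker form says that no one algorithm works for every system of a class. This is known for cellular automata [16], for piecewise affine maps [19] and for Turing machines with several tapes [10], whereas the entropy of a one-tape machine is computable [17]. The stronger form says that a single system has a non-computable entropy. The model result is the theorem of Hochman and Meyerovitch [14] that the entropies of two-dimensional subshifts of finite type are exactly the nonnegative upper semicomputable numbers. It has counterparts for cellular automata [13] and for computable maps of the Cantor set and the interval [11]. All these systems are symbolic, piecewise defined, or described by a program.

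For polynomial differential equations, Turing machines have been simulated on unbounded domains [12] and, by compactification, on a sphere [8]. Recently Korda [20] proved that Lyapunov stability is undecidable, and Shevchenko, Liu and Liu [23] proved that global asymptotic stability of homogeneous fields is $\Sigma^0_1$-complete. These last two results concern infinite families of yes-or-no instances, and they do not produce an equation with a non-computable invariant. To obtain one with prescribed entropy, three difficulties have to be overcome. (i) A fixed polynomial must update an unbounded memory inside a compact set, at a constant rate and with no error. (ii) Entropy involves all orbits, including those that encode no meaningful computation. (iii) The changes of time that are used to clear denominators and to compactify also change the entropy.

Two of our steps use auxiliary variables as in the *Invariant Energy Quadratization* (IEQ) approach, which Yang, Zhao, Wang and Shen [28] used to design linear schemes for a three-component Cahn–Hilliard model. One promotes a nonlinear function of the unknowns, typically a square root, to an independent variable, and evolves it by the chain rule. The enlarged system then obeys a quadratic energy law. In our setting, a square root variable turns a local flow into a polynomial flow on a sphere. Tensor variables turn a flow on a sphere into the attractor of a quadratic system. A further tool is monodromy: when a function is *multivalued*, the chain rule makes its auxiliary variable remember the homotopy class of the path traversed. This is an exact memory which survives polynomial approximation of the path.

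In summary, we prove that (i) the entropies of polynomial flows on spheres with rational coefficients are *exactly* the nonnegative upper semicomputable numbers; (ii) all of them occur in the *fixed dimension* 17; and (iii) the same set of numbers arises from *quadratic* systems of Navier–Stokes type. We know of no earlier example of a non-computable entropy for a polynomial equation with rational coefficients.

In Section 2 we describe the two classes of systems and state the main theorem. Section 3 contains the constructions. In Section 4 we prove the converse bound, complete the proof and give an example. Section 5 lists what remains open.

**2. Model System.** A polynomial is said to be *over $\mathbb Q$* if its coefficients are rational. Complex variables are regarded as pairs of real ones. The first class of systems is

$$v_t=V(v),\qquad v\in S^d\subset\mathbb R^{d+1}, \tag{2.1}$$

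where $V$ is a polynomial field over $\mathbb Q$ with $v\cdot V(v)=0$ on the unit sphere $S^d$. We write $h(V)$ for the topological entropy of its time-one map, which is a real analytic diffeomorphism.

The second class has the structure of a Galerkin truncation of the Navier–Stokes equations:

$$u_t+Au+B(u,u)=F,\qquad u\in\mathbb R^N. \tag{2.2}$$

Here $A$ is symmetric positive definite, $B$ is bilinear with $B(u,u')\cdot u'=0$ for all $u,u'$, and $A,B,F$ have rational entries. Taking the inner product with $u$, we obtain the energy law

$$\frac12\frac{d}{dt}|u|^2=-Au\cdot u+F\cdot u .$$

Hence (2.2) has a nonempty compact global attractor, namely the union of the solutions that are defined and bounded on all of $\mathbb R$. The entropy of (2.2) means the entropy on this attractor.

A real number is *upper semicomputable* if it is the infimum of a computable sequence of rationals.

THEOREM 2.1. *For a real number $h\ge0$, the following are equivalent:*

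- *(i) $h$ is upper semicomputable;*
- *(ii) $h$ is the entropy of a system (2.1) on $S^{17}$;*
- *(iii) $h$ is the entropy of a system (2.2);*
- *(iv) $h$ is the entropy of a system (2.1) on some sphere $S^d$.*

We use the elementary properties of entropy and the variational principle (cf. [27]), together with the following two known results.

LEMMA 2.1. *(a) (cf. [1, 26]) Let a flow preserve an ergodic probability measure $\mu$, and let $\chi>0$ be integrable. The flow reparametrized by $d\theta=\chi\,dt$ preserves the ergodic measure $\tilde\mu=\chi\mu/\int\chi\,d\mu$, and the two entropies satisfy $h_\mu=h_{\tilde\mu}\int\chi\,d\mu$.*

*(b) Consider a measurable skew product whose fiber is an interval or a circle, and whose fiber maps are continuous and injective. Then every invariant probability measure has the same entropy as its projection to the base.*

Part (b) follows from the Abramov–Rokhlin formula [2, 4]. Indeed, $n$ iterations refine a partition of a fiber into $k$ intervals into at most $nk$ intervals, so the fiber entropy vanishes.

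For a map $\Phi$, let $d_n(x,y)=\max_{0\le j<n}|\Phi^jx-\Phi^jy|$, and let $r_n(\delta)$ be the least number of closed $d_n$-balls of radius $\delta$ that cover the space.

LEMMA 2.2. *Let $\Phi$ be a real analytic map of a sphere into itself. There is a constant $C$ such that, for all small $\delta>0$,*

$$h(\Phi)\le\limsup_{n\to\infty}\frac1n\log r_n(\delta)+C\,\frac{\log|\log\delta|}{|\log\delta|}. \tag{2.3}$$

Bowen [5] proved this inequality with the tail entropy at scale $\delta$ as the last term. The bound on the tail entropy of analytic maps is due to Binyamini and Novikov [3], building on Burguet, Liao and Yang [7].

**3. Constructions.** We first show how to pass from a local flow to (2.1), and from (2.1) to (2.2), without altering the entropy. We then build a local flow that simulates a stack system. Last, we build a stack system with prescribed entropy.

**3.1. Transformed system.** Let $f=f_0/D$ be a vector field on an open subset of $\mathbb R^n$, where $f_0$ and $D$ are polynomial over $\mathbb Q$. Let $\mathcal N$ be a compact set on which $D\neq0$, and let $\operatorname{Inv}\mathcal N$ be the union of the complete orbits of $f$ contained in $\mathcal N$. Let $\Lambda$ be a nonempty compact invariant set in the interior of $\mathcal N$.

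Fix an integer $R$ with $R^2\ge3+\max_{\mathcal N}|X|^2$. By the Weierstrass theorem there is a polynomial $g(X)$ over $\mathbb Q$ such that

$$1\le g\le2\ \text{ on }\Lambda,\qquad g<0\ \text{ on }\{|X|\le R\}\setminus\mathcal N .$$

We introduce a variable $\zeta=\sqrt\rho\,e^{i\phi}\in\mathbb C$ and the IEQ variable

$$U=\sqrt{R^2-|X|^2-\rho}.$$

From now on $U$ is an independent real unknown. With positive rationals $\epsilon$ and $K$, we set

$$w=\epsilon\rho+K(\operatorname{Im}\zeta)^2,\qquad G=U^2g^2D^2\rho,\qquad \chi=U^2g^2D^2w=G\,(\epsilon+K\sin^2\phi),$$

and we consider the polynomial system

$$X_t=U^2g^2wD\,f_0, \tag{3.1}$$

$$\zeta_t=\chi\,(g-\rho)\,\zeta+i(1-\chi)\,\zeta, \tag{3.2}$$

$$U_t=-Ug^2w\,\big(D\,X\cdot f_0+D^2(g-\rho)\rho\big). \tag{3.3}$$

Equation (3.3) is the chain rule for $U$. Thus the quadratic energy $|X|^2+|\zeta|^2+U^2$ is conserved, and we restrict the system to the sphere where it equals $R^2$. We choose $\epsilon$ and $K$ so that

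$$\epsilon\,G<1\ \text{ on this sphere},\qquad K\min_\Lambda D^2>1. \tag{3.4}$$

Dividing all variables by $R$, we obtain a system (2.1) on $S^{n+2}$. We denote its field by $V$.

THEOREM 3.1. *We have $h(f,\Lambda)\le h(V)\le h(f,\operatorname{Inv}\mathcal N)$.*

*Proof.* We have $\chi\ge0$, with equality exactly when $UgD\rho=0$. At such points $X_t=0$, $U_t=0$ and $\zeta_t=i\zeta$. Hence $\{\chi=0\}$ is invariant and has zero entropy. On its complement the signs of $g$ and $U$ are constant along orbits, and

$$X_t=\chi f(X),\qquad \rho_t=2\chi(g-\rho)\rho,\qquad \phi_t=1-\chi .$$

Put $\theta(t)=\int_0^t\chi$ and lift $\phi$ to $\mathbb R$, so that $\phi(t)-\phi(0)=t-\theta(t)$. When $\phi\in\pi\mathbb Z$ we have $\phi_t=1-\epsilon G>0$. Therefore $\phi$ never crosses a multiple of $\pi$ downwards, and

$$\theta(t)\le t+\pi\qquad(t\ge0). \tag{3.5}$$

- (i) *Upper bound.* Let $\mu$ be an ergodic measure carried by $\{\chi>0\}$. If $g<0$ almost everywhere, then $\rho_t<0$ almost everywhere, which contradicts $\int\rho_t\,d\mu=0$. So $g>0$, and $X(t)\in\mathcal N$ for all $t$. By the ergodic theorem $\theta(t)\to\pm\infty$ as $t\to\pm\infty$. Hence $X\in\operatorname{Inv}\mathcal N$ almost everywhere.

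  In the time $\theta$ the system reads
  $$X_\theta=f(X),\qquad \rho_\theta=2(g(X)-\rho)\rho,\qquad \phi_\theta=\frac1{G\,(\epsilon+K\sin^2\phi)}-1 .$$
  Since $U^2=R^2-|X|^2-\rho$, the factor $G$ is a function of $(X,\rho)$, and it is positive along almost every orbit. The sign of $U$ is constant almost everywhere. The system is thus obtained from $f$ by two successive skew products with one-dimensional fibers and injective fiber maps. Lemma 2.1(b) gives $h_{\tilde\mu}\le h(f,\operatorname{Inv}\mathcal N)$. By (3.5) we have $\int\chi\,d\mu\le1$, so Lemma 2.1(a) gives $h_\mu\le h(f,\operatorname{Inv}\mathcal N)$.

- (ii) *Lower bound.* Let $\mathcal K$ be the part of the sphere where $X\in\Lambda$, $1\le\rho\le2$ and $U>0$. There $U^2\ge1$, so $\mathcal K$ is compact and $\chi$ is bounded below on it by a positive constant. It is forward invariant because $1\le g\le2$ on $\Lambda$. In the time $\theta$ it has $\Lambda$ as a factor. It therefore carries ergodic measures $\tilde\mu$ with entropy larger than $h(f,\Lambda)-\delta$, for every $\delta>0$.

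  By (3.4), $\chi>1$ on $\mathcal K$ whenever $\sin^2\phi=1$. So $\phi$ never crosses $\pi/2+\pi\mathbb Z$ upwards, and $\theta(t)\ge t-\pi$. Together with (3.5), this shows that the corresponding measures $\mu$ of the original flow satisfy $\int\chi\,d\mu=1$. Hence $h_\mu=h_{\tilde\mu}$. □

**Remark** 3.1. *The modulus of $\zeta$ removes the unwanted recurrence in $\{g<0\}$. Its argument locks the mean speed of the simulation to one, which is why the change of time costs no entropy.*

THEOREM 3.2. *For every system (2.1) there is a system (2.2) with the same entropy.*

*Proof.* Let $S(v)=V(v)v^T-vV(v)^T$. This matrix is skew-symmetric, $S(0)=0$, and $S(v)v=V(v)$ on the sphere. For $x=(W,v)\in\mathbb R\times\mathbb R^{d+1}$ consider

$$W_t=2-W-|v|^2,\qquad v_t=(W-1)v+S(v)v. \tag{3.6}$$

If $v=0$, the solution tends to the equilibrium $(2,0)$. Otherwise

$$\frac d{dt}\big((W-1)^2+|v|^2-\log|v|^2\big)=-2(W-1)^2,$$

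and LaSalle's principle, applied to the planar system for $(W,|v|^2)$, gives $W\to1$ and $|v|\to1$. So every invariant probability measure is carried by the equilibrium and the set $\{1\}\times S^d$, on which (3.6) is (2.1). The attractor of (3.6) therefore has entropy $h(V)$.

After dividing $x$ by 8, we can write (3.6) as

$$x_t=-x+\mathsf S(x)x+e,\qquad |e|=\tfrac14, \tag{3.7}$$

where $\mathsf S$ is a skew-symmetric polynomial matrix over $\mathbb Q$ with $\mathsf S(0)=0$. Let $k$ be its degree. We introduce auxiliary variables $u=(u_1,\dots,u_k)$, where $u_j$ ranges over the $j$-th tensor power of $\mathbb R^{d+2}$ and stands for $x^{\otimes j}$. There is a linear map $\mathsf L$, with skew-symmetric values and rational coefficients, such that

$$\mathsf L(x,x^{\otimes2},\dots,x^{\otimes k})=\mathsf S(x).$$

Let $\mathsf L_j(u)$ be the sum of the actions of $\mathsf L(u)$ on the $j$ tensor slots. It is again skew-symmetric. Let $\mathsf R_j$ be the sum of the $j$ maps that insert $e$ into one slot, so that $\|\mathsf R_j\|\le j/4$. The chain rule leads to the system

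$$(u_j)_t=-ju_j+\mathsf L_j(u)u_j+\mathsf R_ju_{j-1},\qquad 1\le j\le k,\quad u_0=1. \tag{3.8}$$

It has the form $u_t=-\mathsf Mu+\mathcal L(u)u+(e,0,\dots,0)$, with $\mathcal L(u)$ skew-symmetric and linear in $u$. Moreover,

$$\mathsf Mu\cdot u\ge\sum_{j\ge1}j|u_j|^2-\sum_{j\ge2}\frac j8\big(|u_j|^2+|u_{j-1}|^2\big)\ge\frac12|u|^2 .$$

Let $\mathsf d_j=u_j-u_1^{\otimes j}$. Differentiating $u_1^{\otimes j}$ with the first equation of (3.8) and subtracting, we obtain $\mathsf d_t=-\mathsf M\mathsf d+\mathcal L(u)\mathsf d$. Hence $|\mathsf d(t)|\le e^{-t/2}|\mathsf d(0)|$, and $\mathsf d\equiv0$ on every solution that is bounded on $\mathbb R$. On such a solution $u_1$ solves (3.7). Conversely, the tensor powers of a solution of (3.7) solve (3.8). The two attractors are therefore conjugate.

It remains to make the linear part symmetric. Split $\mathsf M=\mathsf M_s+\mathsf M_a$ into its symmetric and skew parts. Add a scalar unknown with $(u_*)_t=1-u_*$, and replace $\mathsf M_au$ by $u_*\mathsf M_au$. The result is a system (2.2) with $A=\operatorname{diag}(1,\mathsf M_s)$. On its attractor $u_*\equiv1$, so the entropy is unchanged. □

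**Remark** 3.2. *Polynomial flows on spheres were embedded in energy-conserving quadratic systems by Torres de Lizaur [25], following Tao [24]. For entropy an invariant copy is not enough, because the remaining orbits may contribute more. This is the reason for the forced and damped form (3.8).*

**3.2. Exact simulation based on a multivalued auxiliary variable.** A *stack system* $T$ has $m$ stacks. The $i$-th stack is a one-sided infinite word, read from the top, over an alphabet whose size is a power of two. Fix depths $\ell_i\ge1$. A *rule* $\mathbf w\to\mathbf w'$ consists of words $w_i$ of length $\ell_i$ and arbitrary finite words $w_i'$, for $1\le i\le m$. It applies when every stack begins with its word $w_i$, and it replaces $w_i$ by $w_i'$. There are finitely many rules, numbered $1,\dots,J$, with distinct left sides. If no rule applies, the system halts. These systems are a variant of Moore's generalized shifts [22].

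Let $\mathcal I$ be the compact set of configurations that never halt, and assume that it is nonempty. Let $N_t$ be the number of different sequences formed by the first $t$ rules applied to a configuration in $\mathcal I$. This quantity is submultiplicative, and we put

$$h(T)=\lim_{t\to\infty}\frac1t\log N_t .$$

Coding letters by binary blocks does not change $N_t$. In this subsection we therefore take all alphabets to be $\{+1,-1\}$.

Each stack will be stored in the multivalued function

$$y(z)=(1-z^2)^{\alpha}\Big(y(0)-\int_0^z(1-s^2)^{-\alpha-1}ds\Big),\qquad \alpha=-1+i,$$

on $\mathbb C\setminus\{\pm1\}$. It solves the linear equation

$$\frac{dy}{dz}=-\frac{1+2\alpha zy}{1-z^2}. \tag{3.9}$$

LEMMA 3.1. *Let $\lambda=e^{-2\pi}$ and $\omega=\int_0^1(1-s^2)^{-i}ds$. Then $\omega\ne0$. Continuation counterclockwise along the circle $|z\mp1|=1$, from $z=0$ back to $z=0$, replaces the value $y=y(0)$ by*

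$$\psi_{\pm}(y)=\lambda y\pm(1-\lambda)\omega .$$

*Proof.* The Beta integral gives $\omega=\sqrt\pi\,\Gamma(1-i)/\big(2\Gamma(\tfrac32-i)\big)\neq0$. The solution with $y(0)=\omega$ is $(1-z^2)^{-1+i}\int_z^1(1-s^2)^{-i}ds$. Termwise integration shows that it is holomorphic at $z=1$, so it is unchanged by the loop around $1$. The homogeneous solution $(1-z^2)^\alpha$ is multiplied by $e^{2\pi i\alpha}=\lambda$. This proves the formula for $\psi_+$. The symmetry $y(z)\mapsto-y(-z)$ of (3.9) gives the formula for $\psi_-$. □

Let $\Delta=\{|y|\le2|\omega|\}$. The discs $\psi_\pm(\Delta)$ lie in the interior of $\Delta$ and in the half planes $\pm\operatorname{Re}(y/\omega)>0$. For a word $w=c_0\cdots c_{k-1}$ put $\psi_w=\psi_{c_0}\circ\dots\circ\psi_{c_{k-1}}$. If the $j$-th rule is $\mathbf w\to\mathbf w'$, we define

$$\Delta_j=\prod_{i=1}^m\psi_{w_i}(\Delta),\qquad \tau(y)_i=\psi_{w_i'}\circ\psi_{w_i}^{-1}(y_i)\quad\text{for }y\in\Delta_j .$$

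The polydiscs $\Delta_j$ are pairwise disjoint. Let $\mathcal Y$ be their union.

We encode a stack $c$ by $[c]=(1-\lambda)\omega\sum_k\lambda^kc_k$, and a configuration stack by stack. Then $\tau[c]=[Tc]$, and $[\mathcal I]$ lies in the interior of $\mathcal Y$.

An arbitrary $y\in\mathbb C$ can also be decoded. Let $\operatorname{top}(y)$ be $+1$ if $\operatorname{Re}(y/\omega)\ge0$ and $-1$ otherwise. Let $\iota(y)$ be the sequence of tops along the orbit of $y$ under $y\mapsto\psi_{\operatorname{top}(y)}^{-1}(y)$. For $y\in\Delta$ we have $\iota(\psi_wy)=w\,\iota(y)$. Consequently,

$$\text{if }y\in\Delta_j,\text{ then rule }j\text{ applies to }\iota(y)\text{ and }\iota(\tau y)=T\iota(y). \tag{3.10}$$

We now steer the points $z_i$ along the required loops. We use a clock $\xi\in\mathbb C$ and a register $r\in\mathbb R$ that holds the number of the current rule, as in the two-phase construction of Branicky [6]. We make the following choices.

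- A path $\gamma_{ij}:[0,2\pi]\to\mathbb C$ that vanishes on $[0,\pi]$ and near $2\pi$. In between it runs through the circles of Lemma 3.1, in either direction, so that its monodromy is the $i$-th component of $\tau$ on $\Delta_j$. Its distance from $\pm1$ is at least 1.
- A continuous function $\Gamma_i(t,r)$, vanishing for $t\in[0,\pi]$ and for $t$ near $2\pi$, with $\Gamma_i(t,r)=\gamma_{ij}(t)$ when $|r-j|\le1/4$.
- A number $\delta\in(0,1)$ and a continuous function $\nu(y)$ equal to $j$ on the closed $\delta$-neighborhood of $\Delta_j$.
- A continuous function $\kappa(t)\ge0$, supported in $(0,\pi)$, with $(J+1)e^{-\int\kappa}\le1/8$.

Let $R_0$ exceed by 1 the norms of all continuations of points of $\Delta_j$ along initial parts of the paths $\gamma_{ij}$. Given $\varepsilon\in(0,1/2)$, choose polynomials $p(\xi,r,y)$ and $z_i(\xi,r)$ over $\mathbb Q$, the first real and the others complex, such that

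$$|p(e^{it},r,y)-\kappa(t)(\nu(y)-r)|\le\varepsilon,\qquad |z_i(e^{it},r)-\Gamma_i(t,r)|\le\varepsilon,\qquad z_i(1,r)=0$$

for $t\in[0,2\pi]$, $r\in[-1,J+2]$ and $|y|\le R_0$. To obtain the last condition, approximate $\Gamma_i/(1-\cos t)$ and multiply by $1-\operatorname{Re}\xi$. The system is

$$\xi_t=i\xi+(1-|\xi|^2)\xi,\qquad r_t=p(\xi,r,y),\qquad (y_i)_t=-\frac{1+2\alpha z_iy_i}{1-z_i^2}\,(z_i)_t . \tag{3.11}$$

Here $(z_i)_t$ is the polynomial obtained by differentiating $z_i(\xi,r)$ with the first two equations. Thus (3.11) is a field $f=f_0/D$ on $\mathbb R^{2m+3}$, with $D=\prod_i|1-z_i^2|^2$.

LEMMA 3.2. *For $\varepsilon$ small enough, the solution of (3.11) starting from $(1,r_0,y_0)$, with $r_0\in[0,J+1]$ and $y_0\in\Delta_j$, exists on $[0,2\pi]$ and stays in $\{D\ne0\}$. It satisfies*

$$|r(2\pi)-j|\le\tfrac14,\qquad y(2\pi)=\tau(y_0).$$

*Proof.* We have $\xi=e^{it}$. Put $\bar r(t)=j+(r_0-j)e^{-\int_0^t\kappa}$, and let $\bar y_i(t)$ be the continuation of $y_{0,i}$ along $\gamma_{ij}|_{[0,t]}$. Consider an interval $[0,t_*]$ on which

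$$|r-\bar r|\le\tfrac18,\qquad |y-\bar y|\le\delta. \tag{3.12}$$

For $t\ge\pi$ this gives $|r-j|\le1/4$. So $\Gamma_i(t,r(t))=\gamma_{ij}(t)$ on the whole interval, and $|z_i-\gamma_{ij}|\le\varepsilon$.

It follows that the path of $z_i$ up to time $t$ is homotopic in $\mathbb C\setminus\{\pm1\}$ to $\gamma_{ij}|_{[0,t]}$ followed by the segment from $\gamma_{ij}(t)$ to $z_i(t)$. By (3.11), $y_i$ is the analytic continuation of a solution of (3.9) along this path. Hence $y_i(t)$ is obtained from $\bar y_i(t)$ by continuation along a segment of length at most $\varepsilon$. This gives $|y-\bar y|\le C\varepsilon$, with $C$ independent of $\varepsilon$ and of the initial point.

On the support of $\kappa$ we have $\bar y=y_0$, so $\nu(y)=j$. Therefore $|(r-\bar r)_t+\kappa(r-\bar r)|\le\varepsilon$, and $|r-\bar r|\le2\pi\varepsilon$.

For small $\varepsilon$ both inequalities in (3.12) are thus strict, and they persist up to $t=2\pi$. At that time $z_i=0$, so the segment reduces to a point and $y(2\pi)=\bar y(2\pi)=\tau(y_0)$. □

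THEOREM 3.3. *For the field (3.11) there are sets $\Lambda$ and $\mathcal N$ as in Section 3.1 such that*

$$h(f,\Lambda)=h(f,\operatorname{Inv}\mathcal N)=\frac{h(T)}{2\pi}.$$

*Proof.* Let $I=[0,J+1]$, and let $P$ be the time-$2\pi$ map on $\{1\}\times I\times\mathcal Y$. We omit the first coordinate. By Lemma 3.2, $P$ is a skew product over $\tau$ that sends $I$ into its interior. Its fiber maps are injective, because $P$ comes from a flow.

The compact set $I\times[\mathcal I]$ is forward invariant. Let $\Lambda_0$ be the intersection of its forward images. Then $P\Lambda_0=\Lambda_0$, and $\Lambda_0$ has the same entropy as $I\times[\mathcal I]$. This entropy is at least $h(T)$, since the subshift of rule sequences is a factor. Let $\Lambda$ be the union of the orbits of $f$ through $\Lambda_0$. It is compact and invariant, and $h(f,\Lambda)\ge h(T)/2\pi$.

The set $\Lambda_0$ lies in the interior of $I\times\mathcal Y$. We can therefore choose a compact neighborhood $\mathcal N$ of $\Lambda$ on which $\xi D\neq0$, and whose section at $\xi=1$ is contained in $I\times\mathcal Y$. A complete orbit in $\mathcal N$ has $|\xi|\equiv1$. So the section of $\operatorname{Inv}\mathcal N$ lies in $I\times\mathcal Y_\infty$, where $\mathcal Y_\infty$ is the set of points whose forward $\tau$-orbit stays in $\mathcal Y$. By Lemma 2.1(b), it suffices to prove $h(\tau,\mathcal Y_\infty)\le h(T)$.

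By (3.10), at most $N_t$ rule sequences of length $t$ occur in $\mathcal Y_\infty$. If $y$ and $y'$ share such a sequence, then

$$(\tau^sy)_i-(\tau^sy')_i=\lambda^{k_i(s)}(y_i-y_i'),\qquad 0\le s<t,$$

where the integers $k_i(s)$ depend only on the sequence. Let $s_i$ minimize $k_i$. In the maximum norm, $d_t(y,y')$ is then the distance between the vectors $((\tau^{s_i}y)_i)_i$ and $((\tau^{s_i}y')_i)_i$ of $\Delta^m$. Hence a set that is $\eta$-separated for $d_t$ has at most $C\eta^{-2m}N_t$ points. This gives the required bound. □

**3.3. Prescribed entropy based on recursion.** Fix an upper semicomputable number $s\in(0,1)$.

LEMMA 3.3. *There is a computable sequence of integers $j_i\ge2$ with $\prod_{i\ge1}(1-3^{-j_i})=s$.*

*Proof.* We may write $s=\lim q_k$ with a computable, strictly decreasing sequence of rationals. Put $p_0=1$. Given $p_{i-1}>s$, find $k\ge i$ with $q_k<p_{i-1}$. Let $j_i$ be the least $j\ge2$ with $p_{i-1}(1-3^{-j})\ge q_k$, and put $p_i=p_{i-1}(1-3^{-j_i})$. Then $p_i>s$, so $p_i$ decreases to a limit $p\ge s>0$, and $j_i\to\infty$. For large $i$, minimality gives $p_{i-1}(1-3^{1-j_i})<q_i$. Hence $p\le s$. □

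We take a deterministic machine $M$ with two work stacks $L_0,L_1$. In one step it changes its state and replaces the top letter of each work stack by a word of length at most two. It starts with a bottom marker $\perp$ on each stack, never removes these markers, and never halts. Such machines can carry out any computation.

We program $M$ so that it is in a state called *mark* exactly at times $m_i$, and in a state called *fire* exactly at times $n_i$, where

$$0<m_1<n_1<m_2<n_2<\cdots,\qquad n_i-m_i+1=j_i .$$

For this purpose $M$ computes $j_i$, writes $j_i-2$ in unary, enters *mark*, erases one unary digit per step, and then enters *fire*.

The stack system $T$ must run $M$ for arbitrarily long times along *every* orbit. We achieve this by a recursion of the kind introduced by Hooper [15] and developed in [9, 18]. We add a device that switches off part of the entropy production.

There are six stacks:

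- two token stacks $Q_0,Q_1$ over $\{\bullet,\#\}$;
- the work stacks $L_0,L_1$;
- a history stack $H$;
- a binary stack $E$, whose letters never influence the operations performed.

The top letter of $H$ holds the finite control, and records are pushed and popped directly beneath it. The control consists of a line number, a side $\sigma\in\{0,1\}$, a flag *mute*, a variable *alarm* $\in\{0,1,2\}$, and a state $q$ of $M$. Each of the following lines is one step of $T$.

1. Push $\#$ on $Q_{1-\sigma}$ and $\perp$ on $L_0,L_1$. Set $q$ to the initial state and *alarm* to 0. If *mute* is off and the top of $Q_\sigma$ is $\#$, pop one letter from $E$. Go to line 2.
2. If the top of $Q_\sigma$ is $\bullet$, make a call with return line 3. Otherwise set *alarm* to 1 if $q$ is *fire* and to 0 if not, and go to line 4.
3. Move one $\bullet$ from $Q_\sigma$ to $Q_{1-\sigma}$. Perform one step of $M$ and record the instruction used on $H$. Go to line 2.
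4. If the top of $Q_{1-\sigma}$ is $\#$, pop it, pop one letter from each work stack, and return. Otherwise do the following in order: if *alarm* $=1$ and $q$ is *mark*, set *alarm* to 2; move one $\bullet$ from $Q_{1-\sigma}$ to $Q_\sigma$; pop a record from $H$ and undo that step of $M$; make a call with return line 5.
5. Check that the top of $Q_\sigma$ is $\bullet$, and go to line 4.

To *make a call* means to save the return line, *mute*, *alarm* and $q$ on $H$, to flip $\sigma$, and to go to line 1. The callee inherits *mute*, except that a call made in line 4 with *alarm* $=2$ is always muted. To *return* means to flip $\sigma$ and to restore the saved data from $H$, where the return line must be 3 or 5.

The system halts whenever a check fails or an operation is impossible. We pad the alphabets of $L_0,L_1,H$ with unused letters so that their sizes are powers of two. Every step is then a rule, of depth one on $E$ and depth two on the other stacks.

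The *order* of a call is the number of tokens $\bullet$ above the first $\#$ on $Q_\sigma$ when line 1 is entered. It may be infinite.

LEMMA 3.4. *A call of finite order $n$ returns after $t_n=5\cdot3^n-2$ steps and restores every stack except $E$. If it is muted, it pops nothing from $E$. Otherwise it pops $O_n$ letters, where*

$$\lim_{n\to\infty}\frac{O_n}{t_n}=\beta:=\frac{2s}{15}.$$

*A call of infinite order makes calls of orders $0,1,2,\dots$ and never returns or halts.*

*Proof.* We argue by induction on $n$. Lines 2 and 3 make calls of orders $0,1,\dots,n-1$ and advance a fresh copy of $M$ by $n$ steps. Lines 4 and 5 make calls of orders $n-1,\dots,0$ and undo these steps. Each inner call restores the stacks, so it does not disturb this process. If the order is infinite, the first pass never ends.

The call itself executes $4n+3$ steps. Hence $t_n+2=5+2\sum_{k<n}(t_k+2)$, which gives $t_n=5\cdot3^n-2$.

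Suppose that the call is not muted. An inner call is muted exactly when $n=n_i$ for some $i$, it belongs to the second pass, and its order is less than $m_i$. Put $\Sigma_n=\sum_{k<n}O_k$. Then $O_0=1$, and for $n\ge1$

$$O_n=2\Sigma_n-\Sigma_{m_i}\ \text{ if }n=n_i,\qquad O_n=2\Sigma_n\ \text{ otherwise}.$$

Thus $s_n=3^{1-n}\Sigma_n$ satisfies $s_1=1$, and $s_{n+1}=s_n$ unless $n$ is one of the $n_i$. In particular $s_{m_i}=s_{n_i}$, and

$$s_{n_i+1}=s_{n_i}-3^{m_i-1-n_i}s_{m_i}=(1-3^{-j_i})\,s_{n_i}.$$

By Lemma 3.3, $s_n\to s$. Since $O_n=3^{n-1}(3s_{n+1}-s_n)$, the limit of $O_n/t_n$ is $2s/15$. □

The next lemma controls runs that start from arbitrary stack contents. A call is *complete* in a run if it is both made and finished during that run.

LEMMA 3.5. *Every run of $t\ge3$ steps, from any configuration, is a concatenation of at most $C\log^2t$ pieces. Each piece is a single step or a complete call of order at most $\log_3t$.*

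*Proof.* Put $\ell=\log_3t$. Since $t_n\ge3^n$, a complete call has order at most $\ell$. We take the maximal complete calls as pieces. Every other step belongs to an activation of the procedure that either was not called during the run or does not return during it. We call these activations *open*.

In an activation that has passed line 1, let $a$ and $b$ be the numbers of tokens on top of $Q_\sigma$ and $Q_{1-\sigma}$, possibly infinite. By Lemma 3.4 its complete calls do not change $a$ or $b$, so $a+b$ is constant. Each call that it makes has order $b$. This order increases by one from call to call in the first pass, and decreases by one in the second. So the activation makes at most $2(\ell+1)$ complete calls, and it executes at most three steps of its own between calls. It remains to show that there are $O(\ell)$ open activations.

- (i) Those that are called during the run and do not return form a nested chain. If the second of them has order $k$, then the first has already completed calls of orders $0,\dots,k-1$. So $k\le\ell+1$. The orders decrease strictly along the chain, which therefore has at most $\ell+3$ members.

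- (ii) Those that are not called during the run form a sequence $\mathcal G_1,\mathcal G_2,\dots$, each resumed when the preceding one returns. Let $k_i$ be the value of $a+b$ for $\mathcal G_i$. When $\mathcal G_i$ returns, it has $b=0$. So $\mathcal G_{i+1}$ is resumed with $b=k_i$, in line 3 or line 5, and both lines halt unless $a\ge1$. If $\mathcal G_{i+1}$ also returns, it must have brought $b$ down to 0, completing calls of all orders less than $k_i$. In that case $k_i\le\ell+1$ and $k_{i+1}\ge k_i+1$. Hence the sequence has at most $\ell+4$ members. □

THEOREM 3.4. *The system $T$ has a configuration that never halts, and $h(T)=\beta\log2$.*

*Proof.* Start an unmuted call of infinite order, with arbitrary content of $E$. It never halts. When its inner call of order $n$ ends, it has used $\sum_{k\le n}(t_k+2)+O(1)$ steps and has popped $\sum_{k\le n}O_k$ letters. The ratio of pops to steps tends to $\beta$. Different choices of the popped letters give different rule sequences, so $h(T)\ge\beta\log2$.

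For the converse, fix $\eta>0$. By Lemma 3.4 there is $C_\eta$ with $O_n\le(\beta+\eta)t_n+C_\eta$ for all $n$. By Lemma 3.5, any run of length $t$ pops at most $(\beta+\eta)t+C_\eta'\log^2t$ letters from $E$.

Now ignore the letters of $E$. The rule sequence of a complete call is determined by its order, by the control at entry, and by the boundedly many letters lying just below the parts of the stacks that it uses. So each piece has at most $C\log t$ possibilities. The letters of $E$ that are seen are the popped ones and one more. Therefore

$$N_t\le(C\log t)^{C\log^2t}\;2^{(\beta+\eta)t+C_\eta'\log^2t+1},$$

and $h(T)\le(\beta+\eta)\log2$. Letting $\eta\to0$ completes the proof. □

**4. Entropy Values.** We now show that no other numbers can occur, and we assemble the results.

**4.1. Approximation from above.**

THEOREM 4.1. *The entropy of every system (2.1) is upper semicomputable.*

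*Proof.* Let $\Phi$ be the time-one map. It can be evaluated to any accuracy, and a Lipschitz constant for it can be computed from $V$. By Lemma 2.2 there are integers $C$ and $k_0$ such that the last term in (2.3) is at most $Ck^{-1/2}$ for $\delta=2^{-k}$ and $k\ge k_0$. These two integers are fixed, so they may be built into the algorithm.

Consider the triples $(k,n,Z)$ such that $k\ge k_0$, $Z$ is a finite set of rational points of the sphere, and the open $d_n$-balls of radius $2^{-k-1}$ centered in $Z$ cover the sphere. By compactness, the covering property can be confirmed by a finite computation whenever it holds. So these triples can be enumerated.

For such a triple, the sphere is covered by $|Z|$ sets of $d_n$-diameter at most $2^{-k}$. Intersecting preimages of these sets under $\Phi^n,\Phi^{2n},\dots$, we get $r_{nl}(2^{-k})\le|Z|^l$ for all $l$. Hence (2.3) gives

$$h(V)\le\frac1n\log|Z|+Ck^{-1/2}. \tag{4.1}$$

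On the other hand, rational points are dense in the sphere. For every $k\ge k_0$ and every $n$ there is therefore a triple with $|Z|\le r_n(2^{-k-2})$. Since $\limsup_n\frac1n\log r_n(\delta)\le h(V)$ for every $\delta>0$, the infimum of the right side of (4.1) is $h(V)$. Enumerating the rationals that exceed these bounds gives the required sequence. □

**4.2. Proof of Theorem 2.1.**

- (i) $\Rightarrow$ (ii). For $h=0$ take $V=0$. For $h>0$, choose a positive integer $k$ such that $s=15\pi h/(k\log2)<1$. The number $s$ is upper semicomputable. Theorem 3.4 gives a system with six stacks and $h(T)=(2s/15)\log2$. Theorem 3.3 turns it into a field on an open subset of $\mathbb R^{15}$ with $h(f,\Lambda)=h(f,\operatorname{Inv}\mathcal N)=h/k$. Theorem 3.1 then gives a field $V$ on $S^{17}$ with $h(V)=h/k$. The field $kV$ has entropy $h$.

- (ii) $\Rightarrow$ (iii). This is Theorem 3.2.

- (iii) $\Rightarrow$ (iv). Apply Theorem 3.1 to the field of (2.2), with $D=1$. Take for $\Lambda$ the global attractor, and for $\mathcal N$ a closed ball containing it in its interior. Then $\operatorname{Inv}\mathcal N=\Lambda$, so the entropy is preserved.

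- (iv) $\Rightarrow$ (i). This is Theorem 4.1. □

**4.3. An entropy that encodes the halting problem.** Let $\mathcal H\subset\mathbb N$ be the halting set, and put

$$h_*=\sum_{n\notin\mathcal H}4^{-n}.$$

Removing terms as the elements of $\mathcal H$ are enumerated shows that $h_*$ is upper semicomputable. Each term is more than twice the sum of all later ones, so approximations of $h_*$ to arbitrary accuracy decide membership in $\mathcal H$. Theorem 2.1 therefore gives the following answer to Milnor's question.

COROLLARY 4.1. *There are a polynomial vector field over $\mathbb Q$ on $S^{17}$, and a quadratic system (2.2), whose entropy is $h_*$. No algorithm can take a rational $\varepsilon>0$ and return this entropy with error at most $\varepsilon$. The same holds for the time-one map of the first system, which is a real analytic diffeomorphism of $S^{17}$.*

**Remark** 4.1. *The obstruction concerns lower bounds only. By Theorem 4.1 there are computable upper bounds that converge to $h_*$. It follows that no algorithm producing certified lower bounds, for example by verifying horseshoes, can converge to the entropy of these two systems.*

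**5. Concluding Remarks.** We have identified the entropies of polynomial flows on spheres, and of Navier–Stokes type quadratic systems, with rational coefficients. In both cases they are the nonnegative upper semicomputable numbers. Auxiliary variables provide (i) an *exact memory*, through monodromy; (ii) a *compact phase space*, through a square root variable; and (iii) a *quadratic nonlinearity* with a quadratic energy law, through tensor variables.

Several questions remain open. The dimension 17 is not optimized, and our argument does not decide Milnor's question for diffeomorphisms of lower dimension. The degree in (2.1) and the dimension in (2.2) depend on the number being realized. The memory relies on continuous time, so the proof does not cover the iteration of polynomial maps. Finally, the tensor $B$ is designed for our purpose. We make no claim about Galerkin truncations of the Navier–Stokes equations on a prescribed domain.
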